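\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,euscript}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\EuScript{O}}
\newcommand{\D}{\EuScript{D}}
\newcommand{\E}{\EuScript{E}}
\newcommand{\F}{\EuScript{F}}
\newcommand{\LL}{\EuScript{L}}
\newcommand{\B}{\EuScript{B}}
\newcommand{\K}{\EuScript{K}}
\newcommand{\PP}{\EuScript{P}}
\newcommand{\T}{\EuScript{T}}
\newcommand{\Sm}{\EuScript{C}}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\Der}{\it Der}
\DeclareMathOperator{\Hom}{\it Hom}
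\DeclareMathOperator{\Ext}{\it Ext}
\DeclareMathOperator{\lct}{lct}

\title{On the splitting of the logarithmic comparison morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a free divisor in a complex manifold $X$, and $j:U=X-D\hookrightarrow X$ the inclusion. We prove, with no homogeneity or Koszul hypothesis, that the comparison morphism
$$\Omega_X^\bu(\log D)\longrightarrow Rj_*\C_U$$
has a multiplicative section in the derived category. In particular, every local cohomology class of the complement of a free divisor is represented by a logarithmic form. The splitting extends to integrable logarithmic connections and to the associated $\D$-modules. For an arbitrary reduced divisor it holds after a twist by $mD$, where $m$ is the largest projective dimension of the modules of logarithmic forms. This bound is sharp.
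\end{abstract}

\section*{Introduction}

Let $X$ be a complex manifold of dimension $n\geq2$, $D\subset X$ a reduced divisor and $j:U=X-D\hookrightarrow X$ the inclusion. The \emph{logarithmic comparison theorem} (LCT) is said to hold for $D$ if the natural morphism
$$c:\Omega_X^\bu(\log D)\longrightarrow Rj_*\C_U$$
is an isomorphism in the derived category.

The LCT holds for normal crossings \cite{De}, for locally quasi-homogeneous free divisors \cite{CNM}, for free divisors of linear Jacobian type \cite{Na} and for hyperplane arrangements \cite{Ba}. For free divisors of linear Jacobian type, Calder\'on Moreno and Narv\'aez Macarro \cite{CN2} proved its analogue with coefficients in $\E(kD)$, where $\E$ is any integrable logarithmic connection and $k\gg0$. Freeness alone does not suffice: plane curves are free, and only the quasi-homogeneous ones satisfy the LCT \cite{CMNC}. See \cite{Su} for a survey, and \cite{Ce} for a recent counterexample to the conjecture that the LCT forces strong Euler homogeneity.

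We show that one half of the comparison needs nothing but freeness (see Theorem \ref{th:free} and Corollary \ref{cor:ilc}):

\medskip
\noindent{\bf Theorem A.} {\it For every free divisor $D$, the morphism $c$ has a section compatible with products, so that $Rj_*\C_U$ is a direct summand of $\Omega_X^\bu(\log D)$. If $\E$ is an integrable logarithmic connection and $\LL$ is its local system on $U$, then, locally on $X$ and for $k\gg0$, $Rj_*\LL$ is a direct summand of $\Omega_X^\bu(\log D)(\E(kD))$.}
\medskip

Thus logarithmic forms never miss a cohomology class of the complement of a free divisor, and the LCT can fail only through an excess of classes. This surjectivity is sometimes called the \emph{weak} logarithmic comparison theorem. To our knowledge it was available, outside the range of the LCT, only in special cases, such as plane curves or linear free divisors at the origin (cf.\ \cite{GMNS}). Theorem A covers, for instance, the discriminants of the versal deformations of all isolated hypersurface singularities, together with their Gauss--Manin connections.

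For divisors that are not free, the distance from freeness bounds the poles that are needed (see Theorem \ref{th:general} and Example \ref{ex:sharp}):

\medskip
\noindent{\bf Theorem B.} {\it Let $D$ be any reduced divisor, and $m$ the largest projective dimension of the stalks of the sheaves $\Omega_X^p(\log D)$. Then $Rj_*\C_U$ is a direct summand of $\Omega_X^\bu(\log D)(mD)$, and similarly with coefficients. For each $m\geq1$ there is a divisor for which the twist cannot be lowered.}
\medskip

In this statement poles of order $m+1$ suffice in every degree. The classical bound of Deligne and Dimca \cite{DD} allows a pole order that grows with the degree of the form.

The proofs combine several known ideas. That the topological complex should be a direct summand of a complex of forms goes back to Bloom and Herrera \cite{BH}. The lifting of vector fields to a functorial resolution was used by Greb, Kebekus and Kov\'acs \cite{GKK} to extend differential forms. The currents in the proof of Theorem B are modelled on those of King \cite{Ki}.

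Section 1 fixes notation and collects facts on resolutions and lattices. Section 2 gives a criterion that produces sections for sheaves and for $\D$-modules at the same time. Theorems A and B are proved in section 3. Section 4 contains applications to complements, Milnor fibres, Hodge filtrations and Bernstein--Sato polynomials.

\section{Notations and preliminary results}

We write $\OO_X$, $\D_X$ and $\Sm_X^{p,r}$ for the sheaves of holomorphic functions, of differential operators and of smooth $(p,r)$-forms. The order filtration of $\D_X$ is $F_\bu\D_X$. The letter $f$ denotes a reduced local equation of $D$.

\subsection{Logarithmic forms and connections}

We recall some facts from \cite{KS}. The sheaves $\Omega_X^p(\log D)$ are reflexive, they are closed under $d$ and $\wedge$, and
\begin{equation}\label{eq:sandwich}
\Omega_X^p\subset\Omega_X^p(\log D)\subset\Omega_X^p(D).
\end{equation}
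The wedge product induces an isomorphism
\begin{equation}\label{eq:dual}
\Omega_X^p(\log D)\simeq\Hom_{\OO_X}\big(\Omega_X^{n-p}(\log D),\Omega_X^n(D)\big),
\end{equation}
since both sides are reflexive and agree outside the singular locus of $D$. The divisor is \emph{free} if the sheaf $\Der(\log D)$ of logarithmic vector fields is locally free. In that case $\Omega^p_X(\log D)$ is the dual of $\bigwedge^p\Der(\log D)$.

Let $m(D)$ be the maximum of the projective dimensions of all stalks of all the $\Omega_X^p(\log D)$. Reflexivity gives $m(D)\leq n-2$, and $m(D)=0$ exactly when $D$ is free.

An \emph{integrable logarithmic connection} (ILC) is a locally free $\OO_X$-module $\E$ of finite rank with an integrable connection $\nabla:\E\to\Omega_X^1(\log D)\otimes\E$. The dual $\E^*$ and the twists $\E(kD)$ are again ILC. Let $\LL$ be the local system of horizontal sections of $\E$ on $U$. The restriction of $\Omega_X^\bu(\log D)(\E)$ to $U$ is a resolution of $\LL$, so adjunction gives the \emph{comparison morphism}
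$$c_\E:\Omega_X^\bu(\log D)(\E)\longrightarrow Rj_*\LL.$$

\subsection{The functorial resolution}

Let $\pi:Y\to X$ be the functorial principalization of the ideal of $D$ (see \cite{BM,Wl} and \cite[3.35, 3.44]{Ko}). We use the following properties.
\begin{enumerate}
\item[a)] The map $\pi$ is proper and an isomorphism over $U$. Locally on $X$ it is a finite sequence of blow-ups with smooth centres.
\item[b)] The divisor $G=\pi^{-1}(D)_{\rm red}=\bigcup G_i$ has simple normal crossings.
\item[c)] The formation of $\pi$ commutes with pull-back by submersions.
\end{enumerate}
Write $\pi^*D=\sum N_iG_i$, and let $K=\sum(\nu_i-1)G_i$ be the relative canonical divisor. The log canonical threshold is $\lct(D)=\inf_i\nu_i/N_i$. From a) one has
\begin{equation}\label{eq:rat}
R\pi_*\OO_Y=\OO_X=R\pi_*\OO_Y(K).
\end{equation}

\begin{lemma}[cf.\ \cite{GKK}]\label{lem:lift}
Every local section $\delta$ of $\Der(\log D)$ lifts to a section $\widetilde\delta$ of $\Der(\log G)$.
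\end{lemma}

\begin{proof}
Let $\varphi:V\times\Delta\to X$ be a local flow of $\delta$, where $\Delta$ is a disc. It is a submersion, and $\varphi^{-1}(D)=(D\cap V)\times\Delta$. By c), the pull-backs of $\pi$ by $\varphi$ and by the first projection are isomorphic. So $\varphi$ lifts to a holomorphic map $\widetilde\varphi:\pi^{-1}(V)\times\Delta\to Y$ which sends $G\times\Delta$ into $G$ and is the inclusion at time $0$. Its derivative at time $0$ is $\widetilde\delta$.
\end{proof}

\begin{lemma}[cf.\ \cite{Fe}]\label{lem:null}
The pull-back of a section of $\Omega_X^q(\log D)(-D)$ is a section of $\Omega_Y^q(\log G)(-G)$.
\end{lemma}

\begin{proof}
Such a section $\eta$ is a holomorphic form whose restriction to the smooth part of $D$ is zero. Hence it pulls back to zero on a resolution $D'\to D$. Some component of $G_i\times_DD'$ maps onto $G_i$, submersively at a general point. Therefore $\pi^*\eta$ restricts to zero on every $G_i$. In local coordinates one sees that the holomorphic forms with this property are the sections of $\Omega_Y^q(\log G)(-G)$.
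\end{proof}

\subsection{Deligne lattices}

\begin{definition}
Let $\E$ be an ILC. A \emph{Deligne lattice} for $\E$ is a locally free $\OO_Y$-submodule $\F\subset\pi^*\E(\star G)$ such that $\F(\star G)=\pi^*\E(\star G)$, the connection on $\F$ is logarithmic along $G$, and no residue has a positive integer as an eigenvalue.

We call $\E$ \emph{admissible} if $\pi^*\E$ contains a Deligne lattice, and \emph{weakly admissible} if $\pi^*\E(K)$ does.
\end{definition}

Admissible connections are weakly admissible, because $K$ is effective. By Deligne's comparison theorem (\cite[II.3.13, II.6.10]{De}, \cite{EV}), the comparison morphism of a Deligne lattice along $G$ is an isomorphism. Consequently
\begin{equation}\label{eq:deligne}
R\pi_*\Omega_Y^\bu(\log G)(\F)\simeq Rj_*\LL.
\end{equation}

\begin{example}\label{ex:rank1}
The trivial connection is admissible, with $\F=\OO_Y$. Suppose that $f$ is a global equation, and let $\E=\OO_Xf^\alpha$ with $\alpha$ real. The residues of $\OO_Yf^\alpha$ are the $\alpha N_i$, and those of $\OO_Y(K)f^\alpha$ are the $\alpha N_i-\nu_i+1$. So $\E$ is admissible for $\alpha\leq0$ and weakly admissible for $\alpha<\lct(D)$.
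\end{example}

\begin{lemma}\label{lem:large}
Let $\E$ be an ILC and $V\subset X$ a relatively compact open set. Then $\E(kD)|_V$ is admissible for $k\gg0$.
\end{lemma}

\begin{proof}
The meromorphic connection $\E(\star D)$ has logarithmic poles along the smooth part of $D$, so it is regular (\cite[II.4.1]{De}, \cite[Cor.~4.3-14]{Me}). Hence $\pi^*\E(\star G)=\F(\star G)$, where $\F$ is Deligne's extension whose residue eigenvalues have real parts in $[0,1)$. This $\F$ is a Deligne lattice. Being coherent, it is contained in $\pi^*(\E(kD))$ over the compact set $\pi^{-1}(\overline V)$ for $k\gg0$.
\end{proof}

\section{Sections of the comparison morphism}

\subsection{Liftings}

By a \emph{bicomplex} we mean a bounded double complex of sheaves $M^{p,r}$ on $X$ which is a differential bigraded module over $\Omega_X^\bu$, with $\Omega_X^p$ in bidegree $(p,0)$. Its columns $M^{p,\bu}$ are complexes of $\OO_X$-modules. A morphism of bicomplexes is an \emph{equivalence} if it is a quasi-isomorphism on each column.

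The complex $\Omega_X^\bu(\log D)(\E)$ is a bicomplex concentrated in $r=0$. A Deligne lattice $\F$ gives the bicomplex
$$\B^{p,r}=\pi_*\big(\Omega_Y^p(\log G)\otimes_{\OO_Y}\F\otimes_{\OO_Y}\Sm_Y^{0,r}\big).$$
By Dolbeault's lemma and (\ref{eq:deligne}), its total complex represents $Rj_*\LL$.

\begin{definition}
A \emph{lifting} of $\E$ is a chain of morphisms of bicomplexes
$$\B=M_0\rightarrow M_1\leftarrow M_2\rightarrow\cdots\leftarrow M_{2l}=\Omega_X^\bu(\log D)(\E)$$
with the following two properties.
\begin{enumerate}
\item[a)] The arrows pointing to the left are equivalences.
\item[b)] There are morphisms $\Omega_U^\bu(\E)\to M_i|_U$ which commute with all the arrows and are the natural ones at both ends.
\end{enumerate}
\end{definition}

To pass to $\D$-modules we use induced modules \cite{MS1}. For a bicomplex $M$, let $\I(M)$ be the total complex of right $\D_X$-modules $M\otimes_{\OO_X}\D_X$, with differential
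$$u\otimes P\longmapsto du\otimes P+\sum_i(dx_i\wedge u)\otimes\partial_iP.$$
It is filtered by the subcomplexes $F_k\I(M)=\bigoplus_{p,r}M^{p,r}\otimes F_{k-n+p}\D_X$. Since $\D_X$ and the $F_l\D_X$ are flat over $\OO_X$, the functors $\I$ and $F_k\I$ turn equivalences into quasi-isomorphisms.

The right action of $\D_X$ on meromorphic $n$-forms gives a morphism
$$\rho_\E:\I\big(\Omega_X^\bu(\log D)(\E)\big)[n]\longrightarrow\Omega_X^n\otimes\E(\star D).$$
When $D$ is free, this is the right-module version of the morphism
\begin{equation}\label{eq:rho}
\D_X\overset{L}{\otimes}_{\D_X(\log D)}\E(D)\longrightarrow\E(\star D)
\end{equation}
studied in \cite[\S\S3--4]{CN1}. In that case $\rho_\E$ is an isomorphism if and only if $c_\E$ is one \cite[Th.~2.1.1]{CN2}.

\begin{proposition}\label{prop:crit}
A lifting of $\E$ induces a section of $c_\E$ in the derived category of sheaves of vector spaces, and a section of $\rho_\E$ in the derived category of right $\D_X$-modules.
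\end{proposition}

\begin{proof}
Taking total complexes, we obtain $\sigma:Rj_*\LL\to\Omega_X^\bu(\log D)(\E)$. By b), $c_\E\circ\sigma$ restricts to the identity on $U$. By adjunction, an endomorphism of $Rj_*\LL$ is determined by its restriction to $U$. So $c_\E\circ\sigma$ is the identity.

Induced modules commute with proper direct images \cite[\S3]{MS1}. Thus $\I(\B)$ represents the $\D$-module direct image $\pi_+$ of $\I(\Omega_Y^\bu(\log G)(\F))$. The divisor $G$ is free and $c_\F$ is an isomorphism, so $\rho_\F$ is an isomorphism. Since $\pi$ is an isomorphism over $U$, we get
\begin{equation}\label{eq:IB}
\I(\B)[n]\simeq\pi_+\big(\Omega_Y^n\otimes\pi^*\E(\star G)\big)\simeq\Omega_X^n\otimes\E(\star D).
\end{equation}
Now apply $\I$ to the lifting and compose with $\rho_\E$. The result is an endomorphism of the module $\Omega_X^n\otimes\E(\star D)$ which is the identity on $U$. This module has no nonzero section supported on $D$, so the endomorphism is the identity.
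\end{proof}

\section{Main results}

\subsection{The splitting theorem for free divisors}

In this subsection $D$ is free. We regard the locally free sheaf $\pi^*\Omega_X^p(\log D)$ as a subsheaf of $\Omega_Y^p(\star G)$. The key point is that it contains all the logarithmic forms of the resolution.

\begin{lemma}\label{lem:key}
For every $p$ one has $\Omega_Y^p(\log G)\subset\pi^*\Omega_X^p(\log D)$.
\end{lemma}

\begin{proof}
Let $\delta_1,\dots,\delta_n$ be a local basis of $\Der(\log D)$, and $\omega_1,\dots,\omega_n$ the dual basis. A local section $\beta$ of $\Omega_Y^p(\log G)$ is given outside $G$ by
$$\beta=\sum_{i_1<\dots<i_p}\beta(\widetilde\delta_{i_1},\dots,\widetilde\delta_{i_p})\;\pi^*(\omega_{i_1}\wedge\dots\wedge\omega_{i_p}).$$
By Lemma \ref{lem:lift} the $\widetilde\delta_i$ are logarithmic along $G$, so the coefficients are holomorphic.
\end{proof}

\begin{theorem}\label{th:free}
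Let $D$ be a free divisor and $\E$ a weakly admissible ILC. Then $\E$ has a lifting. Hence $Rj_*\LL$ is a direct summand of $\Omega_X^\bu(\log D)(\E)$ through $c_\E$, and $\E(\star D)$ is a direct summand of $\D_X\overset{L}{\otimes}_{\D_X(\log D)}\E(D)$ through {\rm(\ref{eq:rho})}.

This applies to $\E=\OO_X$. In that case the lifting can be chosen to consist of morphisms of sheaves of commutative differential graded algebras.
\end{theorem}

\begin{proof}
Let $\F\subset\pi^*\E(K)$ be a Deligne lattice, and put
$$\PP^p=\pi^*\big(\Omega_X^p(\log D)\otimes\E\big)\otimes\OO_Y(K)\ \subset\ \Omega_Y^p\otimes\pi^*\E(\star G).$$
Lemma \ref{lem:key} gives the two inclusions
$$\Omega_Y^p(\log G)\otimes\F\subset\PP^p,\qquad\Omega_Y^1(\log G)\wedge\PP^p\subset\PP^{p+1}.$$

Let $g$ be a local section of $\OO_Y(K)$ and $\eta$ a local section of $\Omega_X^p(\log D)\otimes\E$. Then
$$\nabla(g\,\pi^*\eta)=dg\wedge\pi^*\eta+g\,\pi^*\nabla\eta.$$
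Since $K$ is supported on $G$, the form $dg$ is a section of $\Omega_Y^1(\log G)(K)$. So both terms lie in $\PP^{p+1}$. It follows that $\PP^\bu$ is a differential graded $\Omega_Y^\bu$-module which contains $\Omega_Y^\bu(\log G)(\F)$. We obtain morphisms of bicomplexes
$$\B\longrightarrow\pi_*\big(\PP^\bu\otimes_{\OO_Y}\Sm_Y^{0,\bu}\big)\longleftarrow\Omega_X^\bu(\log D)(\E),$$
the second one being the pull-back of forms.

The $p$-th column of the middle term represents $R\pi_*\PP^p$. The sheaf $\Omega_X^p(\log D)\otimes\E$ is locally free, so the projection formula and (\ref{eq:rat}) give
$$R\pi_*\PP^p=\Omega_X^p(\log D)\otimes\E.$$
Thus the second arrow is an equivalence. Over $U$, the first arrow is the identity and the second is the Dolbeault resolution. So we have a lifting, and Proposition \ref{prop:crit} applies.

For $\E=\OO_X$, take $\F=\OO_Y$ and omit the factor $\OO_Y(K)$. The argument is unchanged, by the first equality in (\ref{eq:rat}). The three bicomplexes are now algebras for the wedge product, and both arrows are multiplicative.
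\end{proof}

\begin{corollary}\label{cor:ilc}
Let $D$ be a free divisor, $\E$ any ILC and $V\subset X$ a relatively compact open set. For $k\gg0$, the morphism
$$\Omega_X^\bu(\log D)(\E(kD))\longrightarrow Rj_*\LL$$
has a section over $V$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{th:free} with Lemma \ref{lem:large}.
\end{proof}

\begin{remark}
The construction of the lifting uses only that $\Der(\log D)$ is a locally free sheaf of logarithmic vector fields, closed under brackets and equal to the tangent sheaf on $U$. It therefore applies to any sheaf $\mathfrak a$ with these properties, whether or not $D$ is free, with $\bigwedge^\bu\mathfrak a^*$ in place of $\Omega_X^\bu(\log D)$.

For example, suppose that $X$ has a holomorphic Poisson structure which is symplectic exactly on $U$. Taking for $\mathfrak a$ the sheaf generated by the Hamiltonian fields, we find that $H^*(U,\C)$ is a direct summand of the Poisson cohomology of $X$.
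\end{remark}

\subsection{The splitting theorem for arbitrary divisors}

When $D$ is not free, the projection formula is no longer available. We replace it by duality, and remove the resulting higher $\Ext$ sheaves one at a time. Each step costs one pole.

\begin{theorem}\label{th:general}
Let $D$ be a reduced divisor, $m=m(D)$, and $\E$ an admissible ILC. Then $\E(mD)$ has a lifting. Hence $c_{\E(mD)}$ and $\rho_{\E(mD)}$ have sections.
\end{theorem}

\begin{proof}
\emph{Step 1: bicomplexes of currents.} For $k\geq0$ put
$$\K_k^\bu=\Omega_X^\bu(\log D)\big(\E^*(-(k+1)D)\big),\qquad\T_k^{p,r}=\Hom_{\OO_X}\big(\K_k^{n-p},\Db^{n,r}\big),$$
where $\Db^{n,r}$ is the sheaf of currents of type $(n,r)$. The sheaves $\K_k^q\otimes_{\OO_X}\Sm_X^{0,s}$ form the complex $\K_k^\bu\otimes_{\Omega_X^\bu}\Sm_X^\bu$, whose differential we still denote by $\nabla$.

By partitions of unity, a section of $\T_k^{p,r}$ on an open set $V$ is the same thing as a linear form $T$ on $\Gamma_c(V,\K_k^{n-p}\otimes\Sm_X^{0,n-r})$ such that $\varphi\mapsto T(\eta\otimes\varphi)$ is a current for each local section $\eta$ of $\K_k^{n-p}$. As for ordinary currents, we set
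$$(dT)(\psi)=(-1)^{p+r+1}T(\nabla\psi),\qquad(\theta\wedge T)(\psi)=(-1)^{p+r}T(\theta\wedge\psi)$$
for $\theta\in\Omega_X^1$. These operations preserve the continuity condition, because $\nabla(\eta\otimes\varphi)$ involves only $\varphi$ and its first derivatives. So $\T_k$ is a bicomplex. Its restriction to $U$ is the complex of currents with values in $\E$.

The complex $\Db^{n,\bu}$ is a resolution of $\Omega_X^n$. Its stalks are injective modules over the stalks of $\OO_X$, by the division theorem for distributions \cite[Ch.~VII]{Ma}. Therefore
\begin{equation}\label{eq:ext}
\mathcal H^r(\T_k^{p,\bu})=\Ext^r_{\OO_X}(\K_k^{n-p},\Omega_X^n).
\end{equation}
This has three consequences.
\begin{enumerate}
\item[i)] The sheaves (\ref{eq:ext}) vanish for $r>m$.
\item[ii)] For $r=0$ they form the complex $\Omega_X^\bu(\log D)(\E(kD))$. The terms are identified by (\ref{eq:dual}). The differentials agree on $U$, hence everywhere, since the terms are torsion-free.
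\item[iii)] For $r\geq1$, the restriction morphism $\T_k\to\T_{k+1}$ induces zero on (\ref{eq:ext}). Indeed, by (\ref{eq:sandwich}) the inclusion $\K_{k+1}^q\subset\K_k^q$ factors through the locally free sheaf $\Omega_X^q\otimes\E^*(-(k+1)D)$.
\end{enumerate}

\emph{Step 2: a morphism $\B\to\T_0$.} Define $\B$ with a Deligne lattice $\F\subset\pi^*\E$. Let $\beta$ be a section of $\B^{p,r}$ on $V$, and $\psi$ a compactly supported section of $\K_0^q\otimes\Sm_X^{0,s}$ on $V$. By Lemma \ref{lem:null}, $\pi^*\psi$ is a section of $\Omega_Y^q(\log G)(-G)\otimes\pi^*\E^*\otimes\Sm_Y^{0,s}$. Contracting $\F$ with $\pi^*\E^*$, we see that $\beta\wedge\pi^*\psi$ is a section of
$$\Omega_Y^{p+q}(\log G)(-G)\otimes\Sm_Y^{0,r+s}\ \subset\ \Sm_Y^{p+q,r+s}.$$
So it is a \emph{smooth} form on $Y$, and it has compact support because $\pi$ is proper.

For $(q,s)=(n-p,n-r)$ we put $T_\beta(\psi)=\int_Y\beta\wedge\pi^*\psi$. This defines a section of $\T_0^{p,r}$. In all bidegrees, the identity
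$$d(\beta\wedge\pi^*\psi)=\nabla\beta\wedge\pi^*\psi+(-1)^{p+r}\beta\wedge\pi^*\nabla\psi$$
holds outside $G$, and so on $Y$ by continuity. Stokes' theorem then gives $dT_\beta=T_{\nabla\beta}$. Thus $\beta\mapsto T_\beta$ is a morphism of bicomplexes.

\emph{Step 3: truncation.} We define two sub-bicomplexes $Z_r\T_k$ and $B_r\T_k$ of $\T_k$. In each column, both contain all the terms of degree $<r$ and nothing in degree $>r$. In degree $r$, the first consists of the cycles of the column and the second of its boundaries.

For $r\geq1$, the inclusion $Z_{r-1}\T_k\subset B_r\T_k$ is an equivalence. By i), so is $Z_m\T_0\subset\T_0$. By iii), restriction sends $Z_r\T_k$ into $B_r\T_{k+1}$ for $r\geq1$. We obtain a chain
$$\B\to\T_0\leftarrow Z_m\T_0\to B_m\T_1\leftarrow Z_{m-1}\T_1\to\cdots\to B_1\T_m\leftarrow Z_0\T_m.$$
By ii), its last term is $\Omega_X^\bu(\log D)(\E(mD))$. Over $U$, all the arrows are inclusions between complexes of currents which contain $\Omega_U^\bu(\E)$. So the chain is a lifting, and Proposition \ref{prop:crit} concludes the proof.
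\end{proof}

Theorem B follows, by Example \ref{ex:rank1} and Lemma \ref{lem:large}, once sharpness is checked.

\begin{example}\label{ex:sharp}
Let $m\geq1$, and let $D=\{f=0\}\subset\C^{m+2}$ be the cone over a smooth hypersurface $Z\subset\mathbb P^{m+1}$ of degree at least $m+2$. Then $m(D)\leq m$, and $H^{m+2}(U,\C)$ is the primitive cohomology $H^m_{\rm prim}(Z)$.

By Griffiths' theorem \cite{Gr}, the classes of the forms $g\,dx/f^m$ span only $F^1H^m_{\rm prim}(Z)$. This is a proper subspace, since $h^{0,m}(Z)\neq0$. Hence $\Omega_X^\bu(\log D)((m-1)D)\to Rj_*\C_U$ has no section. It follows that $m(D)=m$ and that the twist in Theorem \ref{th:general} is optimal for $D$.
\end{example}

\begin{remark}
The other morphism considered in \cite{CN2}, namely $j_!\LL^\vee\to\Omega_X^\bu(\log D)(\E^*(-D))$, has a retraction for every reduced $D$ and every admissible $\E$. By Lemma \ref{lem:null}, pull-back maps its target to $R\pi_*\Omega_Y^\bu(\log G)(\F^*(-G))$, which is $j_!\LL^\vee$ by \cite{EV}. This is essentially the argument of \cite{BH}. It cannot simply be dualized, since the complexes involved need not be constructible and their terms need not be locally free.
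\end{remark}

\section{Applications to cohomology and to $D$-modules}

\subsection{Complements and Milnor fibres}

\begin{corollary}\label{cor:stein}
Let $V\subset X$ be a Stein open set. Every class in $H^p(V-D,\C)$ is represented by a closed form in $\Gamma(V,\Omega_X^p(\log D)(mD))$, where $m=m(D)$.

If $D$ is free, every class is represented by a closed logarithmic form, and the algebra $H^*(V-D,\C)$ is a retract of the algebra $H^*\Gamma(V,\Omega_X^\bu(\log D))$. In particular, a free divisor satisfies the LCT if and only if the maps induced by $c$ on the stalks of the cohomology sheaves are injective.
\end{corollary}

\begin{proof}
On a Stein open set, the hypercohomology of a bounded complex with coherent terms is the cohomology of its global sections. Apply Theorems \ref{th:general} and \ref{th:free}.
\end{proof}

\begin{corollary}
Let $f$ be a reduced weighted homogeneous polynomial of degree $e$, for positive integer weights, which defines a free divisor in $\C^n$. Let $M=f^{-1}(1)$. Then $H^p(M,\C)$ is spanned by the restrictions of the logarithmic $p$-forms $\omega$ which are homogeneous of some weight $l\in\{0,\dots,e-1\}$ and satisfy
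$$d\omega=\frac le\,\frac{df}{f}\wedge\omega.$$
\end{corollary}

No assumption is made here on the singularities of $D$ away from the origin.

\begin{proof}
The action of $\C^*$ defines a cyclic covering $M\times\C^*\to U$ of degree $e$. The direct image of the constant sheaf is the sum of the local systems of the connections $\OO_Xf^{-l/e}$, $0\leq l<e$, which are admissible. By Theorem \ref{th:free}, $H^p(M\times\C^*,\C)$ is spanned by closed forms $f^{-l/e}\omega$ with $\omega$ logarithmic on $\C^n$.

Averaging over the unit circle does not change the class, and replaces $\omega$ by its component of weight $l$. Finally, the restriction $H^p(M\times\C^*,\C)\to H^p(M,\C)$ is surjective.
\end{proof}

\subsection{Hodge filtrations and Bernstein--Sato polynomials}

We index the Hodge filtration of $\OO_X(\star D)$ as in \cite{MP}, so that it starts with $F_0\subset\OO_X(D)$.

\begin{corollary}\label{cor:hodge}
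Let $D$ be a reduced divisor and $m=m(D)$.
\begin{enumerate}
\item[1)] If $X$ is projective, then $F^pH^k(U,\C)$ is contained in the image of $\mathbb H^k\big(X,\Omega_X^{\geq p}(\log D)(mD)\big)$.
\item[2)] For every $k\geq0$, one has $F_k\OO_X(\star D)\subset F_k\D_X\cdot\OO_X((m+1)D)$.
\item[3)] The roots of the local Bernstein--Sato polynomials of $D$ are greater than $-m-2$.
\end{enumerate}
\end{corollary}

For $m=0$, part 2) extends to all free divisors the inclusion of the Hodge filtration in the order filtration, proved in \cite{CNS} under the strong Koszul hypothesis. Part 3) refines the bound $-n$ which follows from \cite{MS2}.

\begin{proof}
For 1) and 2) we use the lifting of $\OO_X(mD)$ given by Theorem \ref{th:general}, with $\F=\OO_Y$.

1) The space $F^pH^k(U,\C)$ is by definition the image of $\mathbb H^k(X,\B^{\geq p,\bu})$. The lifting can be restricted to the columns of index at least $p$.

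2) Under (\ref{eq:IB}), the sheaf $\Omega_X^n\otimes F_k\OO_X(\star D)$ is the image of $\mathcal H^n(F_k\I(\B))$ \cite[\S3]{MP}. Applying $F_k\I$ to the lifting, we find that it is contained in the image of $\mathcal H^n\big(F_k\I(\Omega_X^\bu(\log D)(mD))\big)$. That image is $\Omega_X^n((m+1)D)\cdot F_k\D_X$.

3) We work with germs at a point. Let $\gamma\leq-m-1$ be real. The connection $\OO f^{\gamma+m+1}$ is admissible, so Theorem \ref{th:general} gives $\D f^\gamma=\OO[f^{-1}]f^\gamma$. In other words, the module
$$Q=\OO[f^{-1},s]f^s/\D[s]f^s$$
satisfies $Q=(s-\gamma)Q$.

The quotient $\D[s]f^{s-l}/\D[s]f^{s-l+1}$ has minimal polynomial $b_f(s-l)$, and $b_f(\gamma-l)\neq0$ for $l\gg0$. So the localization of $Q$ at $s=\gamma$ is killed by a power of $s-\gamma$, and is therefore zero. Taking $l=1$ gives $b_f(\gamma-1)\neq0$. All the roots of $b_f$ are rational \cite{Ka}, and the claim follows.
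\end{proof}

\subsection{Divisors of linear Jacobian type}

In \cite{CN2} the twist needed for the comparison is controlled by a Bernstein--Sato polynomial of $\E$. The splitting theorem replaces this by a condition on residues.

\begin{corollary}
Let $D$ be a free divisor of linear Jacobian type. Then $c_\E$ is an isomorphism for every weakly admissible ILC $\E$.
\end{corollary}

\begin{proof}
The question is local. The divisor is Koszul free \cite[Prop.~1.6.7]{CN2}. By \cite[Prop.~1.5.3]{CN2} and its proof, the complex
$$\mathcal M_k=\D_X\overset{L}{\otimes}_{\D_X(\log D)}\E(kD)$$
is a holonomic module. It has a good filtration whose graded module is the tensor product of $\E(kD)$ with the quotient of $\operatorname{Gr}\D_X$ by the symbols of the logarithmic vector fields. So its characteristic cycle does not depend on $k$.

By \cite[Th.~3.2.6]{CN2}, $\mathcal M_k\simeq\E(\star D)$ for $k\gg0$. By Theorem \ref{th:free}, the morphism $\mathcal M_1\to\E(\star D)$ is surjective. Its kernel has zero characteristic cycle, so it vanishes. Hence $\rho_\E$ is an isomorphism, and so is $c_\E$.
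\end{proof}

For $\E=\OO_X$ this recovers the LCT of \cite{CNM,Na}. For a general free divisor the summand complementary to $Rj_*\C_U$ need not vanish \cite{CMNC}, and we have not attempted to describe it.

\end{document}
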